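\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\mad}{mad}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\noindent\emph{Proof.} }{\hfill$\Diamond$\vspace{1em}}
\newcommand{\dbl}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Edge-coloring graphs optimally in time $2^{o(n^2)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an optimal edge-coloring of a simple $n$-vertex graph can be found deterministically in time $2^{O(n^2/\log\log n)}$.
Earlier algorithms take time $2^{\Theta(n^2)}$ on dense graphs, and it was an open problem whether time $2^{o(n^2)}$ is possible.
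For list edge-coloring it is impossible under the Exponential Time Hypothesis, by a result of Kowalik and Soca\l a~\cite{KS}.
Our algorithm rests on a structural theorem: a $\Delta$-edge-colorable graph splits into large pieces that are almost entirely bipartite and a remainder of small degree, without wasting a single color.
This is a counterpart, for dense graphs, of the decomposition used by Kowalik~\cite{Kowalik24} to color sparse graphs.
\end{abstract}

\section{Introduction}

A {\em $k$-edge-coloring} of a graph $G$ is a partition of its edges into $k$ matchings, one for each {\em color}. The least possible $k$ is the {\em chromatic index} $\chi'(G)$.
All our graphs are simple. We write $n$, $m$ and $\Delta$ for the number of vertices, the number of edges and the maximum degree of the input graph.
Vizing~\cite{Vizing} proved that $\chi'(G)\in\{\Delta,\Delta+1\}$, and a coloring with $\Delta+1$ colors can be found in polynomial time.
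Deciding between the two values is NP-complete~\cite{Holyer}.
We study how fast it can be done.

\begin{table}[t]
\begin{center}
\begin{tabular}{c|c|c}
\toprule
Graph class & Time & Reference\\
\midrule
bipartite & polynomial & K\H{o}nig~\cite{Konig}\\
$\Delta\ge 2\mad(G)$ & $O(m\mad(G)^7\log n)$ & Kowalik~\cite{Kowalik24}\\
$\Delta=3$ & $O(1.344^n)$ & Kowalik~\cite{Kowalik09}\\
regular & $2^{(\Delta-1)n/2}n^{O(1)}$ (r) & Bj\"orklund et al.~\cite{BHKK}\\
general & $2^{m}n^{O(1)}$ & Bj\"orklund et al.~\cite{BHK}\\
general & $2^{m-3n/5}n^{O(1)}$ (r) & Akmal and Koana~\cite{AK}\\
general & $2^{O(n^2/\log\log n)}$ & {\bf This work}\\
\bottomrule
\end{tabular}
\caption{\label{table}Algorithms for optimal edge-coloring. Randomized ones are marked (r), and $\mad(G)$ is the maximum average degree of a subgraph of $G$.}
\end{center}
\end{table}

\subsection{Exact algorithms for general graphs}

The vertex coloring algorithm of Bj\"orklund, Husfeldt and Koivisto~\cite{BHK}, applied to the line graph, computes $\chi'(G)$ in time $2^mn^{O(1)}$.
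Later work~\cite{BHKK,AK} reduced the exponent by a term linear in $n$, see Table~\ref{table}.
For dense graphs all these bounds are $2^{\Theta(n^2)}$, whereas most classical graph problems can be solved in time $2^{O(n\log n)}$.

It has been a well-known open problem either to solve edge-coloring in time $2^{o(n^2)}$ or to exclude this under the Exponential Time Hypothesis (ETH), see Kowalik and Soca\l a~\cite{KS}.
They proved that under ETH there is no such algorithm for {\em list} edge-coloring of simple graphs.
For the problem without lists, Kulikov and Mihajlin~\cite{KM} found a barrier to proving lower bounds from the Strong ETH.

\subsection{Sparse and very dense graphs}

The problem becomes easier at both ends of the density range.
Kowalik~\cite{Kowalik24} colors graphs of bounded $\mad(G)$ and with $\Delta\ge2\mad(G)$ optimally in quasilinear time.
At the other end, the Overfull Conjecture of Chetwynd and Hilton~\cite{CH} predicts that for $\Delta>n/3$ a counting condition determines $\chi'(G)$.
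It holds for large regular graphs with $\Delta\ge n/2$~\cite{CKLOT}, following an approximate version by Perkovi\'c and Reed~\cite{PR}; see~\cite{CMS,CFS} for recent progress.
However, the counting condition is no longer sufficient at $\Delta=n/3$. So even the full conjecture would leave out graphs with, say, $\Delta=n/10$.

\subsection{Our result}

We settle the open problem on the algorithmic side.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which finds a $\chi'(G)$-edge-coloring of a given simple $n$-vertex graph $G$ in time $2^{O(n^2/\log\log n)}$.
\end{theorem}

Together with~\cite{KS}, this shows that under ETH edge-coloring is strictly easier than list edge-coloring, when time is measured in terms of $n$.
The result is purely asymptotic, as the hidden constants are very large.

\subsection{Outline of the approach}

We start from the decomposition principle behind Kowalik's algorithm~\cite{Kowalik24}.
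Adapting a technique of Zhou, Nakano and Nishizeki~\cite{ZNN}, he splits the edges into pieces whose maximum degrees add up to exactly $\Delta$, such that each piece needs no extra color for a simple reason.
The pieces are then colored from disjoint palettes.
His reason is sparsity, through the Vizing Adjacency Lemma. In a regular graph all the pieces must be regular, so we need another reason, and we use K\H{o}nig's theorem: a bipartite graph of maximum degree $g$ is $g$-edge-colorable.

Such a decomposition also speeds up an exponential algorithm.
A dynamic program over the edges normally remembers the {\em set} of colors used at each vertex.
For a bipartite piece with $g$ colors it needs only the {\em number} of edges at each vertex, which takes $\log(g+1)$ bits instead of $g$.
(Logarithms are binary.)

Formally, a {\em template} for $k$ colors on a vertex set $V$ is a partition of the colors into nonempty groups $T_1,\ldots,T_t$, with a partition $V=Y_i\cup L_i\cup R_i$ for each $i$.
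A coloring {\em follows} the template if every edge with a color in $T_i$ either lies inside $Y_i$ or joins $L_i$ to $R_i$.
The {\em weight} of the template is
\[\sum_{i=1}^t\bigl(|Y_i|\,|T_i|+|V|\log(|T_i|+1)\bigr).\]
Theorem~\ref{thm:main} is an easy consequence of the following existence result.

\begin{theorem}\label{thm:template}
Every $\Delta$-edge-colorable $n$-vertex graph has a $\Delta$-edge-coloring which follows a template of weight $O(n^2/\log\log n)$.
\end{theorem}

To prove it, we embed the graph in a regular one and peel off the groups one at a time, always keeping a valid coloring of the rest.
To get one group, we cut the graph into expanders joined by very few edges.
These few edges keep their current colors. This is how we use the hypothesis: it guarantees that all parity and balance conditions inside the expanders are met.
We then sample a small set of colors and recolor their edges inside each expander, so that the edges left for the end form a regular bipartite graph.

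Several ingredients have known precursors.
Reserving a bipartite graph and finishing with K\H{o}nig's theorem is the strategy of Perkovi\'c and Reed~\cite{PR}; Ferber and Jain~\cite{FJ} use bipartite pieces to color sparse expanders.
Lemma~\ref{lem:system} is a quantitative relative of the decomposition of dense regular graphs by K\"uhn, Lo, Osthus and Staden~\cite{KLOS}.
Removing random matchings with prescribed marginals appears, for example, in the work of Assadi~\cite{Assadi}. Our Step~3 resembles the cover-down step of iterative absorption~\cite{BKLO}.

\subsection{Organization of the paper}

Section~\ref{sec:exp} finds expanders in dense regular graphs and shows that they survive sampling.
Section~\ref{sec:match} provides random perfect matchings in expanders.
In Section~\ref{sec:group} we extract one group of colors, and in Section~\ref{sec:main} we deduce Theorems~\ref{thm:template} and~\ref{thm:main}.
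Section~\ref{sec:concl} lists open problems.

\section{Expanders in dense regular graphs}\label{sec:exp}

In Sections~\ref{sec:exp}--\ref{sec:group}, $N$ is sufficiently large, $\eps=50/\log\log N$, and $G=(V,E)$ is a $k$-regular graph on $N$ vertices with $k\ge\eps N$.
We write $x=y\pm z$ for $|x-y|\le z$. All constants in $O(\cdot)$ are absolute.

Let $\partial W$ be the set of edges with exactly one endpoint in $W$.
A graph $J$ is an {\em $h$-expander} if $|\partial W|\ge h|W|$ for all $W\subseteq V(J)$ with $|W|\le|V(J)|/2$.
The definition gives the following at once.

\begin{observation}\label{obs}
Delete some vertices and edges from an $h$-expander, so that each remaining vertex loses at most $t$ incident edges. Then the result is an $(h-t)$-expander.
\end{observation}

A {\em pair} $(A,B)$ consists of two nonempty vertex sets that are either equal (a {\em plain} pair) or disjoint (a {\em split} pair).
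An edge {\em belongs} to the pair if it has the form $ab$ with $a\in A$ and $b\in B$.
For a graph $H$, let $H\dbl{A,B}$ be the bipartite graph with a copy of $A$ on the left and a copy of $B$ on the right, in which two copies on different sides are adjacent when their originals are adjacent in $H$.

A {\em $\delta$-system} is a family of pairs whose sets $A\cup B$ are disjoint and cover all but at most $\delta N$ vertices, such that each covered vertex is incident to at least $k-\delta N$ edges belonging to its pair.
Edges that belong to a pair of the system are {\em interior}, and the others are {\em exceptional}.
We need a system in which $\delta$ is far smaller than the expansion.

\begin{lemma}\label{lem:system}
There are a number $\gamma$ with $N^{-o(1)}\le\gamma\le1/\log N$ and a $\gamma^{700}$-system with at most $2/\eps$ pairs, such that $G\dbl{A,B}$ is a $\gamma k$-expander for each of its pairs $(A,B)$.
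\end{lemma}

\begin{proof}
Let $r=\lceil2/\eps\rceil$ and $\gamma_j=(\log N)^{-1500^{r-j}}$ for $j=1,\ldots,r$.
Since $1500^{r-1}\le\sqrt{\log N}$, all $\gamma_j$ lie in the required range.
Let the {\em rank} of a system be the number of its plain pairs plus twice the number of its split pairs.
In a $\gamma_j^{700}$-system each of the sets $A,B$ has more than $k/2$ vertices, so the rank is less than $2/\eps\le r$.
The pair $(V,V)$ forms a $\gamma_1^{700}$-system of rank $1$.
Hence it suffices to show that for $j<r$, a $\gamma_j^{700}$-system which fails the expansion condition for $\gamma=\gamma_j$ yields a $\gamma_{j+1}^{700}$-system of larger rank.

Let $W$ witness the failure in $G\dbl{A,B}$, and let $W$ consist of $A'\subseteq A$ on the left and $B'\subseteq B$ on the right.
Then $|\partial W|<\gamma k|W|\le\gamma N^2$.
Some vertex of $W$ has fewer than $\gamma k$ edges in $\partial W$, so $|W|>k/2$. The complement of $W$ is at least as large.
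If $(A,B)$ is split, replace it by $(A',B')$ and $(A\setminus A',B\setminus B')$.
If it is plain, replace it by the plain pairs on $A'\cap B'$ and on $A\setminus(A'\cup B')$, and the split pair $(A'\setminus B',B'\setminus A')$.
In both cases every edge that stops being interior has a copy in $\partial W$.

Remove from the pairs all vertices incident to more than $\sqrt\gamma N$ such edges. There are at most $2\sqrt\gamma N$ of them.
Each remaining vertex has lost at most $3\sqrt\gamma N$ interior edges in total. In particular, if one set of a pair is now empty then so is the other, and we discard that pair.
As $\gamma^{700}+3\sqrt\gamma\le\gamma_{j+1}^{700}$, we obtain a $\gamma_{j+1}^{700}$-system.

Both $W$ and its complement have more than $4\sqrt\gamma N$ elements, so both contain a copy of a remaining vertex.
Thus in the split case both new pairs survive. In the plain case the new split pair survives, or both new plain pairs do.
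So the rank increases.
\end{proof}

The next lemma says that a random-like set of vertices inherits expansion.

\begin{lemma}\label{lem:subset}
Let $J=G\dbl{A,B}$ be a $\gamma k$-expander of minimum degree at least $k/2$, where $\gamma\le1$. Let $0<p\le1$ and $V'\subseteq V(J)$.
For $a$ on the left and $b$ on the right, let $w(a,b)$ be the number of walks of length three from $a$ to $b$, and let $w'(a,b)$ count those with both inner vertices in $V'$. Assume that
\begin{enumerate}[$(i)$]
\item every vertex of $J$ has between $pk/2$ and $2pk$ neighbors in $V'$, and
\item $w'(a,b)\ge p^2w(a,b)-\xi N^2$ for all $a,b$, where $\xi=p^4\gamma\eps^4/768$.
\end{enumerate}
Then $J[V']$ is a $(p\gamma k/2304)$-expander.
\end{lemma}

\begin{proof}
Let $W\subseteq V'$ with $|W|\le|V'|/2$, and let $t$ be the number of edges between $W$ and $V'\setminus W$.
If $|W|\le pk/4$, then $t\ge pk|W|/4$ by $(i)$. So assume $|W|>pk/4$.

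For $u\in V(J)$, let $f(u)$ be the probability that a uniformly random neighbor of $u$ in $V'$ lies in $W$.
For an edge $uv$ put $\pi_{uv}=f(u)(1-f(v))+f(v)(1-f(u))$, and let $\Pi=\sum_{uv\in E(J)}\pi_{uv}$.

We first bound $\Pi$ from below. Let $X=\{u:f(u)\ge\frac12\}$.
Edges of $\partial X$ have $\pi_{uv}\ge\frac12$, so the smaller of $X$ and its complement has at most $2\Pi/(\gamma k)$ vertices.
Also $\pi_{uv}\ge\min\{f(u),1-f(u)\}$, which gives $\sum_u\min\{f(u),1-f(u)\}\le4\Pi/k$.
Hence one of the sums $\sum_uf(u)$ and $\sum_u(1-f(u))$ is at most $6\Pi/(\gamma k)$.
By $(i)$ and the minimum degree, both sums are at least $|W|\cdot\frac{k/2}{2pk}$.
Therefore $\Pi\ge\gamma k|W|/(24p)$.

For the upper bound, let $\sum^*$ range over all $a,b\in V'$, with $a$ on the left and $b$ on the right, exactly one of which is in $W$.
A walk counted by $\sum^*w'(a,b)$ uses one of the $t$ edges, so $\sum^*w'(a,b)\le3t(2pk)^2$. By $(i)$ and $(ii)$,
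\[\Pi\le\frac4{p^2k^2}\sum\nolimits^*w(a,b)\le\frac{4}{p^4k^2}\bigl(12p^2k^2t+\xi N^4\bigr)\le\frac{48t}{p^2}+\frac{\gamma k^2}{192}.\]
The last term is at most $\gamma k|W|/(48p)$, so $t\ge p\gamma k|W|/2304$.
\end{proof}

From now on $\gamma$ is the number from Lemma~\ref{lem:system} and
\[\Lambda=\lceil\gamma^{-3}\rceil,\qquad\text{so that}\qquad\log^3N\le\Lambda\le N^{o(1)}.\]
In particular, one factor of $\Lambda$ outweighs any constant times any fixed power of $1/\eps$.
Expansion is also inherited by a random set of colors.

\begin{lemma}\label{lem:colors}
Fix a $k$-edge-coloring of $G$. Let $G\dbl{A,B}$ be a $(p\gamma k/2304)$-expander of maximum degree at most $2pk$.
Choose $q\ge\Lambda^3/p$ colors independently and uniformly, and let $H$ be the union of their matchings, with multiplicity.
Then $H\dbl{A,B}$ is a $(pq/\Lambda)$-expander with probability at least $1-N^{-2}$.
\end{lemma}

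\begin{proof}
Let $\lambda_2$ denote the second smallest eigenvalue of the Laplacian.
By Cheeger's inequalities~\cite{Mohar}, an $h$-expander of maximum degree $D$ has $\lambda_2\ge h^2/(2D)$, and every multigraph is a $(\lambda_2/2)$-expander.
The Laplacian of $H\dbl{A,B}$ is a sum of $q$ independent Laplacians of matchings, each positive semidefinite and of norm at most $2$.
On the space orthogonal to the all-ones vector, the least eigenvalue of its expectation is
\[\mu=\frac qk\,\lambda_2(G\dbl{A,B})=\Omega(\gamma^2pq),\qquad\text{so}\qquad\mu\ge4pq/\Lambda\ge4\Lambda^2.\]
By the matrix Chernoff bound~\cite[Theorem 1.1]{Tropp}, the least eigenvalue of such a sum is below $\mu/2$ with probability at most $2Ne^{-\mu/16}\le N^{-2}$.
\end{proof}

\section{Perfect matchings in expanders}\label{sec:match}

Call a pair $(A,B)$ {\em even} if it is plain and $|A|$ is even, or it is split and $|A|=|B|$.
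The following lemma lets an expander correct small errors in a fractional matching.

\begin{lemma}\label{lem:match}
Let $(A,B)$ be an even pair, and let $S$ and $K$ be disjoint sets of edges belonging to it, such that $S\dbl{A,B}$ is an $h$-expander with $h\ge6$.
Give weight $a>0$ to each edge of $S$ and weight $b$ to each edge of $K$, where $0\le b\le ah/4$.
Assume that the total weight at every vertex of $A\cup B$ is $1\pm ah/2$.
Then there is a random perfect matching of $A\cup B$, contained in $S\cup K$, which includes each edge of $K$ with probability exactly $b$.
\end{lemma}

\begin{proof}
Let $e(v)$ be $1$ minus the total weight at $v$.
In $S\dbl{A,B}$, regard $e$ as a supply on the left and as a demand on the right.
The two totals agree. For a plain pair this is trivial, and for a split pair it follows from $|A|=|B|$.
The net supply of a set $W$ with at most half of the vertices is at most $ah|W|/2\le(a/2)|\partial W|$ in absolute value.
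By the max-flow min-cut theorem, there are values in $[-a/2,a/2]$ on the edges of $S\dbl{A,B}$ which sum to $e(v)$ at each copy of $v$.
Add them to the weights on $S$; for a plain pair, add the average over the two copies of an edge.
We get weights $x$ with total exactly $1$ at each vertex, lying in $[a/2,3a/2]$ on $S$ and equal to $b$ on $K$.

It remains to see that $x$ is a convex combination of perfect matchings.
For a split pair this holds because the graph is bipartite.
For a plain pair, by Edmonds' theorem~\cite{Edmonds} we must check that $x(\partial W)\ge1$ for each odd set $W$. We may assume $3\le|W|\le|A|/2$.
Expansion, applied to both copies of $W$, shows that at least $h|W|$ edges of $S$ leave $W$. So $x(\partial W)\ge ah|W|/2$, which suffices if $|W|\ge2/(ah)$.
Otherwise, since all weights are at most $ah/4$, each vertex of $W$ sends weight at least $\frac12$ out of $W$, and again $x(\partial W)\ge1$.
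\end{proof}

When we need only the existence of a perfect matching, we use the lemma with $K=\emptyset$ and $b=0$.

\section{Extracting one group of colors}\label{sec:group}

This whole section is the proof of the following theorem.

\begin{theorem}\label{thm:group}
Assume that $G$ is $k$-edge-colorable.
Then there are a $k$-edge-coloring of $G$, a set $T$ of at least $\log N$ colors, and a partition $V=Y^*\cup L^*\cup R^*$ with $|Y^*|\le N/\log N$, such that every edge with a color in $T$ lies inside $Y^*$ or joins $L^*$ to $R^*$.
\end{theorem}

Fix a $k$-edge-coloring, called {\em old}. Each color class is a perfect matching.
Fix the system from Lemma~\ref{lem:system}, which is a $\Lambda^{-210}$-system.
For a color $c$, let $Z_c$ be the set of endpoints of exceptional edges of color $c$.
For each pair $(A,B)$ of the system, the interior edges of color $c$ match $(A\cup B)\setminus Z_c$ perfectly. Hence, whenever this set is nonempty,
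\begin{equation}\label{eq:even}
(A\setminus Z_c,\,B\setminus Z_c)\text{ is an even pair.}
\end{equation}
We use the parameters
\[d=\Lambda^{81},\qquad g=\Lambda^{66},\qquad s=\Lambda^{63},\qquad\rho=\Lambda^{60},\qquad\theta=\Lambda^{-12},\qquad\eta=\Lambda^{-24}.\]
The group $T$ will have $g$ colors, and $d$ further colors will help to form it.

\subsection{Random choices}

Choose $g+d$ colors independently and uniformly. Let $T$ consist of the first $g$ and $Q$ of the other $d$.

\begin{claim}\label{cl:holes}
With probability $1-o(1)$ the chosen colors are distinct and:
\begin{enumerate}[(H1)]
\item $|Z_c|\le\Lambda^{-120}N$ for each $c\in T\cup Q$;
\item each vertex covered by the system lies in $Z_c$ for at most $\Lambda$ colors $c\in T\cup Q$;
\item for each vertex $v$ and each $c\in T\cup Q$, at most $\Lambda$ edges with old colors in $T\cup Q$ lead from $v$ to $Z_c$.
\end{enumerate}
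\end{claim}

\begin{claimproof}
Distinctness follows from $(g+d)^2=o(k)$.
There are at most $2\Lambda^{-210}N^2$ exceptional edges, so the average of $|Z_c|$ is at most $\Lambda^{-209}N$. Now (H1) follows from Markov's inequality, as $(g+d)\Lambda^{-89}=o(1)$.
A covered vertex lies in $Z_c$ with probability at most $\Lambda^{-209}$.
Given a color $c$ satisfying (H1), another random color matches $v$ into $Z_c$ with probability at most $|Z_c|/k\le\Lambda^{-119}$, because $G$ is simple.
So in (H2) and (H3) we count independent events of total probability below $\frac12$. At least $\Lambda-1$ of them occur with probability at most $2^{1-\Lambda}$, and a union bound finishes the proof.
\end{claimproof}

Next we partition each pair $(A,B)$ of the system as $A\cup B=Y\cup L\cup R$, independently of $Q$.
Put $\kappa=2$ if the pair is plain and $\kappa=1$ if it is split.
Each vertex independently goes to $Y$ with probability $\theta$.
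Otherwise, in a plain pair it goes to $L$ or $R$ with equal probability. In a split pair it goes to $L$ if it is in $A$ and to $R$ if it is in $B$.
Then we move to $Y$ all vertices of the pair that lie in $\bigcup_{c\in T}Z_c$.
Finally we move vertices from the larger of $L$ and $R$ to $Y$, until $|L|=|R|$.

\begin{claim}\label{cl:part}
With probability $1-o(1)$, the following hold for every pair.
\begin{enumerate}[(P1)]
\item $|Y|\le2\theta N$.
\item Each vertex of the pair has $\theta k\pm\Lambda^{-50}k$ interior edges to $Y$. Each vertex of $A$ has $(1-\theta)k/\kappa\pm\Lambda^{-50}k$ interior edges to $R$, and the same holds for $B$ and $L$.
\item $G\dbl{A\cap Y,B\cap Y}$ and $G\dbl{L,R}$ are $(p\gamma k/2304)$-expanders, for $p=\theta$ and $p=(1-\theta)/\kappa$, respectively.
\end{enumerate}
\end{claim}

\begin{claimproof}
Consider the partition before the moves.
By Hoeffding's inequality, all the sizes and degrees in question are within $N^{2/3}$ of their means.
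For (P3) we use Lemma~\ref{lem:subset}. The inner vertices of a walk of length three are copies of distinct vertices of $G$, so $w'(a,b)$ has mean $p^2w(a,b)$.
A single vertex affects $w'(a,b)$ by at most $2N$. By McDiarmid's inequality, all these counts are within $N^{5/3}$ of their means.

By (H1), the set $\bigcup_{c\in T}Z_c$ has at most $\Lambda^{-54}N$ vertices. By (H1) and~\eqref{eq:even}, $|A|$ and $|B|$ differ by at most $\Lambda^{-120}N$.
So at most $3\Lambda^{-54}N$ vertices of the pair are moved.
This gives (P1), (P2) and $w'(a,b)\ge p^2w(a,b)-\Lambda^{-50}N^2$.
Since $\Lambda^{-50}\le\theta^4\gamma\eps^4/768$, Lemma~\ref{lem:subset} gives (P3).
\end{claimproof}

For each pair, let $Q_1$ be the first $\rho$ colors of $Q$, let $Q_2$ be the next $\kappa(g+s)$, and let $Q_3$ be the remaining $q\ge d/2$ colors.
Among the edges belonging to the pair, define three sets:
\begin{itemize}
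\item $S$, the edges with old colors in $Q_1$;
\item $F$, the edges between $L$ and $R$ with old colors in $Q_2$;
\item $C$, the edges inside $Y$ with old colors in $Q_3$.
\end{itemize}

\begin{claim}\label{cl:sample}
With probability $1-o(1)$, the following hold for every pair.
\begin{enumerate}[(E1)]
\item $S\dbl{A,B}$ is a $(\rho/\Lambda)$-expander with degrees $\rho\pm\Lambda$. In a plain pair, every vertex has at least $\rho/3$ edges of $S$ to each of $L$ and $R$.
\item $F\dbl{L,R}$ is a $(g/\Lambda)$-expander with degrees $g+s\pm O(\theta g)$.
\item $C\dbl{A\cap Y,B\cap Y}$ is a $(\theta q/\Lambda)$-expander with degrees $\theta q\pm O(\Lambda^{54})$.
\item Each vertex of the pair has $O(\theta g)$ interior edges to $Y$ with old colors in $Q_2$.
\end{enumerate}
\end{claim}

\begin{claimproof}
Condition on $T$ and the partitions.
The expansion statements follow from Lemma~\ref{lem:colors}, using Lemma~\ref{lem:system} and (P3). For (E2) note that $(1-\theta)(g+s)\ge g$.
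By Hoeffding's inequality, the number of interior edges with old colors in $Q_i$ from any vertex to any of $Y,L,R$ is within $|Q_i|^{2/3}$ of its mean.
The degree statements now follow from (P2) and (H2).
\end{claimproof}

Fix an outcome satisfying all three claims.
Uncolor all interior edges with old colors in $T\cup Q$. The other edges never change color.
We recolor each pair separately, so from now on we fix one pair $(A,B)$ and consider only its vertices and edges.
For each $c\in T\cup Q$ we must find a perfect matching of $(A\cup B)\setminus Z_c$, and these matchings must partition the uncolored edges.

\subsection{Step 1: closing off $Y$}

For each $c\in T$ in turn, we give color $c$ to a perfect matching of $Y\setminus Z_c$ made of unused edges of $C$.

To see that it exists, note that $Z_c$ avoids $L\cup R$ and $|L|=|R|$. So by~\eqref{eq:even}, the restriction of our pair to $Y\setminus Z_c$ is even.
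By (H3), deleting $Z_c$ and the used edges costs each remaining vertex at most $g+\Lambda=O(\Lambda^{-3}\theta q)$ edges of $C$.
By (E3) and Observation~\ref{obs}, Lemma~\ref{lem:match} applies with $a=1/(\theta q)$ and $h=\theta q/(2\Lambda)$.

Now every vertex of $Y$ sees all colors of $T$, and no vertex of $L\cup R$ sees any.

\subsection{Step 2: coloring the bulk}

Each $y\in Y$ reserves $s$ of its edges to $L\cup R$ with old colors in $Q_2$. These exist by (H2) and (E4).
Let $F'$ be the set of reserved edges.
Let $K$ consist of the uncolored edges outside $S\cup F\cup F'$, and put $D=d-s-\rho$.
A vertex of $L\cup R$ has $g+d\pm\Lambda$ uncolored edges, and a vertex of $Y$ has $d\pm\Lambda$.
By (E1), (E2) and (E4), every vertex therefore has degree
\begin{equation}\label{eq:K}
D\pm O(\theta g)=D\bigl(1\pm O(\Lambda^{-27})\bigr)
\end{equation}
in $K$.

\begin{claim}\label{cl:bulk}
We can complete $D-\rho$ colors of $Q$ with edges of $K\cup S$, so that at each vertex at most $2\rho$ edges of $K$ stay uncolored and $O(\Lambda^{57})$ edges of $S$ are used.
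\end{claim}

\begin{claimproof}
We process the colors one by one.
Let $k_t(v)$ be the number of uncolored edges of $K$ at $v$ after $t$ colors. Put
\[d_t=D-(1-\eta)t\ge\rho\qquad\text{and}\qquad z_t(v)=k_t(v)/d_t.\]
We stop as soon as the invariant $z_t(v)=1\pm\Lambda^{-26}$ fails for some $v$.
While it holds, the number of used edges of $S$ at $v$ is at most
\[t-\bigl(k_0(v)-k_t(v)\bigr)\le\eta t+2\Lambda^{-26}D=O(\Lambda^{57})=O(\Lambda^{-3}\rho).\]

Let $c$ be the next color. Delete $Z_c$ and the colored edges.
By (E1), (H3) and Observation~\ref{obs}, what remains of $S\dbl{A,B}$ is an $h$-expander for $h=\rho/(2\Lambda)$.
Give weight $a=\eta/\rho$ to the remaining edges of $S$ and $b=(1-\eta)/d_t$ to those of $K$.
The total weight at a vertex is
\[(1-\eta)\bigl(1\pm\Lambda^{-26}\pm\Lambda/\rho\bigr)+\eta\bigl(1\pm O(\Lambda^{-3})\bigr)=1\pm O(\Lambda^{-26}).\]
Since $ah=\Lambda^{-25}/2$ and $b\le1/\rho$, Lemma~\ref{lem:match} applies by~\eqref{eq:even}. We give color $c$ to its random matching.

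It remains to show that with positive probability we never stop.
Fix $v$. Let $j$ be the number of uncolored edges of $K$ at $v$ that have an endpoint in $Z_c$.
The matching uses an edge of $K$ at $v$ with probability $b(k_t(v)-j)$.
As $d_{t+1}=(1-b)d_t$, the conditional expectation of $z_{t+1}(v)$ is $z_t(v)+bj/d_{t+1}$.

If $v\notin Z_c$, then $j\le\Lambda$ by (H3), so the last term is at most $\Lambda/d_{t+1}^2$.
The case $v\in Z_c$ occurs at most $\Lambda$ times by (H2), and then the term is at most $2/\rho$.
Since $\sum_td_t^{-2}=O(1/\rho)$, these terms add up to $O(\Lambda/\rho)$.
Moreover, $z_{t+1}(v)$ differs from its conditional expectation by at most $1/d_{t+1}$.
By Azuma's inequality, the sum of these differences up to a given time exceeds $\Lambda^{-28}$ in absolute value with probability $\exp(-\Omega(\Lambda^{-56}\rho))=\exp(-\Omega(\Lambda^4))$.
By~\eqref{eq:K} and a union bound over $v$ and $t$, the invariant holds throughout with probability $1-o(1)$.
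At the end $d_t\le\rho+\eta D=\rho+O(\Lambda^{57})$, so $k_t(v)\le2\rho$.
\end{claimproof}

\subsection{Step 3: coloring the stray edges}

Let $Q'$ be the set of the $s+2\rho$ colors of $Q$ not yet completed.
We say that a vertex is {\em open} for $c\in Q'$ if it currently has no edge of color $c$. Initially, this means that it is not in $Z_c$.
Since $G$ is $k$-regular, each vertex has as many uncolored edges as missing colors. So throughout this step,
\begin{equation}\label{eq:count}
v\text{ has }\ |\{c\in Q':v\text{ is open for }c\}|+g\cdot[v\notin Y]\ \text{ uncolored edges,}
\end{equation}
where $[v\notin Y]$ is $1$ if $v\notin Y$ and $0$ otherwise.
Call an uncolored edge {\em stray} if it does not join $L$ to $R$.
By Claim~\ref{cl:bulk} and (E4), a vertex of $L\cup R$ has at most $4\rho$ stray edges. A vertex of $Y$ has at most $3\rho$ stray edges inside $Y$.

\begin{claim}\label{cl:stray}
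The stray edges can be properly colored with colors of $Q'$ so that for each $c\in Q'$:
\begin{enumerate}[$(i)$]
\item no vertex of $Y$ is open for $c$;
\item $L$ and $R$ contain equally many vertices open for $c$;
\item each vertex of $L\cup R$ has $O(\Lambda^{-3}g)$ neighbors in $F$ that are not open for $c$.
\end{enumerate}
\end{claim}

\begin{claimproof}
Let $P_c$ be the set of endpoints of the stray edges colored $c$ so far.
Define the {\em test sets} at the start of this step as follows: for each $u\in L\cup R$, the set of its neighbors in $F$; and for each $y\in Y$, the set $U_y$ of vertices of $L\cup R$ joined to $y$ by stray edges.
All test sets have size at least $s$, and $|U_y|\le2s$.
We color in four phases, and we stop if ever
\begin{equation}\label{eq:test}
|P_c\cap U|>18\Lambda^{-3}|U|\quad\text{for some $c\in Q'$ and some test set $U$.}
\end{equation}

{\em Phase 1.} Color the stray edges inside $Y$ greedily. This is possible because at most $6\rho+2\Lambda<s$ colors are forbidden for an edge.

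{\em Phase 2.} Process the vertices $y\in Y$ one by one.
By~\eqref{eq:count}, $y$ is open for exactly $\ell=|U_y|\ge s$ colors.
Form a bipartite graph between these colors and $U_y$, joining $c$ to $u$ if $u$ is open for $c$.
A vertex $u$ has at most $4\rho+\Lambda$ non-neighbors on the other side. By (H3) and the stopping rule, a color has at most $\Lambda+18\Lambda^{-3}\ell$.
Both numbers are below $\ell/4$, so a perfect matching exists by Hall's theorem.
Choose one uniformly at random and color the edges $yu$ accordingly.

Here a given edge $yu$ gets a given color $c$ with probability at most $2/\ell\le2/s$.
Indeed, in a matching that contains $uc$, the vertex $u$ can exchange colors with at least $\ell/2-1$ other vertices, and the original matching can be recovered from the result.

After Phase 2, condition $(i)$ holds.
In a split pair there are no more stray edges and $(ii)$ follows from~\eqref{eq:even}, so the next two phases concern plain pairs only.
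Let $2\beta_c$ be the number of vertices open for $c$ in $L$ minus the number in $R$.
By~\eqref{eq:even}, $\beta_c$ is an integer. Since $|L|=|R|$, we have $|\beta_c|\le(|Z_c|+|Y|)/2\le2\theta N$.
Let $e_L$ and $e_R$ count the uncolored edges inside $L$ and inside $R$.
Summing~\eqref{eq:count} over $L$ and over $R$ shows that, from now on,
\begin{equation}\label{eq:balance}
e_L-e_R=\sum_{c\in Q'}\beta_c.
\end{equation}

{\em Phase 3.} For each $c\in Q'$, while $\beta_c>0$, give color $c$ to a uniformly random uncolored edge inside $L$ whose endpoints are both open for $c$. This decreases $\beta_c$ by one. While $\beta_c<0$, do the same inside $R$.

There are always at least $\rho N/\Lambda$ edges to choose from.
Indeed, $|L|\ge\eps N/3$ by (P2). So by (E1) and Claim~\ref{cl:bulk}, the phase starts with at least $\eps\rho N/24$ uncolored edges inside $L$.
It colors at most $4s\theta N$ edges in total.
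Also, at most $8\theta N$ vertices of $L$ are not open for $c$, and they meet at most $32\theta\rho N$ stray edges.
Both losses are $O(\Lambda^{-9}\rho N)$. The same holds for $R$.

{\em Phase 4.} Now all $\beta_c$ are zero, so $e_L=e_R$ by~\eqref{eq:balance}.
Group the remaining stray edges into couples, each with one edge inside $L$ and one inside $R$.
For each couple in turn, give both edges one color, chosen uniformly among those for which all four endpoints are open.
There are at least $s-4(4\rho+\Lambda)\ge s/2$ such colors. All $\beta_c$ stay zero, which gives $(ii)$.

We now bound the probability of stopping. Fix $c$ and a test set $U$.
Phase 1 does not touch $U$, and each later random choice adds at most four vertices to $P_c\cap U$.
We sum the conditional expectations of these increments.
In Phases 2 and 4 an edge gets color $c$ with conditional probability at most $2/s$, so they contribute at most $4\rho|U|\cdot2/s=8\Lambda^{-3}|U|$.
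Phase 3 contributes at most $2\theta N\cdot4\rho|U|\cdot\Lambda/(\rho N)\le\Lambda^{-3}|U|$.

We use the following standard fact. If $X_1,X_2,\ldots\in[0,1]$ and their expectations conditioned on the past always sum to at most $\mu$, then $\mathrm E\,2^{\sum X_i}\le e^\mu$, and hence $\Pr(\sum X_i>2\mu)\le e^{-\mu/3}$.
Applied to our increments divided by four, it shows that $c$ and $U$ cause~\eqref{eq:test} with probability $\exp(-\Omega(\Lambda^{-3}s))$.
There are at most $N^2$ choices of $c$ and $U$, so with positive probability we never stop.
Then $(iii)$ follows from (E2) and (H3).
\end{claimproof}

\subsection{Step 4: finishing the coloring}

For each $c\in Q'$ in turn, we match the vertices open for $c$ by unused edges of $F$ and give these edges color $c$.
By Claim~\ref{cl:stray}, the open vertices in $L$ and in $R$ form an even split pair.
Deleting the other vertices and the used edges costs each open vertex at most $2s+O(\Lambda^{-3}g)=O(\Lambda^{-3}g)$ edges of $F$.
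By (E2) and Observation~\ref{obs}, the degrees are then $g(1\pm O(\Lambda^{-3}))$, and Lemma~\ref{lem:match} applies with $a=1/g$ and $h=g/(2\Lambda)$.

All colors of $Q$ are now complete.
The uncolored edges all join $L$ to $R$, and each vertex of $L\cup R$ misses exactly the $g$ colors of $T$.
So these edges form a $g$-regular bipartite graph, and we color it with $T$ by K\H{o}nig's theorem.

Having done this for every pair, we have a $k$-edge-coloring of $G$.
Let $L^*$ be the union of the sets $L$, let $R^*$ be the union of the sets $R$, and let $Y^*$ contain all other vertices.
The exceptional edges with colors in $T$ and the edges colored in Step 1 lie inside $Y^*$. All other edges with colors in $T$ join $L^*$ to $R^*$.
Finally, $|T|=g\ge\log N$, and $|Y^*|\le\Lambda^{-210}N+(2/\eps)\cdot2\theta N\le N/\log N$ by (P1).
This proves Theorem~\ref{thm:group}.\qed

\section{The main algorithm}\label{sec:main}

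We now return to an arbitrary graph $G$ with $n$ vertices and maximum degree $\Delta$.
The next lemma is used only in the analysis.

\begin{lemma}\label{lem:regular}
If $G$ is $\Delta$-edge-colorable, then it is a subgraph of a simple, $\Delta$-regular, $\Delta$-edge-colorable graph on $4n$ vertices.
\end{lemma}

\begin{proof}
Color $G$ and add $3n$ isolated vertices.
For each color $c$ in turn, let $U$ be the set of vertices missing $c$. Then $|U|$ is even and at least $3n$.
All degrees are at most $\Delta<n$, so the complement of the current graph, restricted to $U$, has minimum degree at least $|U|/2$.
By Dirac's theorem it has a perfect matching, which we add with color $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:template}]
We may assume that $n$ is large. Take the supergraph from Lemma~\ref{lem:regular}, and let $N=4n$ and $\eps=50/\log\log N$.
While its degree is at least $\eps N$, apply Theorem~\ref{thm:group}, record the group $T$ with its partition and its colored edges, and delete these edges.
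What remains is again regular, and it is colored by the remaining colors, so we can continue.
When fewer than $\eps N$ colors remain, they form one last group, for which $Y_i$ is the whole vertex set.

Restrict the coloring and the partitions to $G$.
Each group but the last contributes to the weight at most
\[|T_i|\left(\frac N{\log N}+n\,\frac{\log(|T_i|+1)}{|T_i|}\right)=|T_i|\cdot O\left(\frac{n\log\log n}{\log n}\right).\]
The last group contributes $O(\eps n^2)$.
Since $\sum_i|T_i|=\Delta<n$, the weight is $O(n^2/\log\log n)$.
\end{proof}

\begin{lemma}\label{lem:dp}
Given $G$ and a template of weight $w$, in time $2^wn^{O(1)}$ one can find an edge-coloring that follows the template, or decide that there is none.
\end{lemma}

\begin{proof}
We assign each edge either to a single color of some $T_i$, provided that it lies inside $Y_i$, or to a whole group $T_i$, provided that it joins $L_i$ to $R_i$.
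Call an assignment {\em valid} if for every $i$, each vertex of $Y_i$ gets each color of $T_i$ at most once, and each vertex of $L_i\cup R_i$ gets at most $|T_i|$ edges assigned to the group $T_i$.

A coloring that follows the template gives a valid assignment.
Conversely, in a valid assignment the edges assigned to the group $T_i$ form a bipartite graph of maximum degree at most $|T_i|$ which avoids $Y_i$.
By K\H{o}nig's theorem we can color it with $T_i$ in polynomial time, and we get a coloring that follows the template.

We find a valid assignment by dynamic programming over the edges.
For each $i$, a state stores a subset of $T_i$ for each vertex of $Y_i$, and a counter in $\{0,\ldots,|T_i|\}$ for each other vertex.
There are at most $2^w$ states. After each edge we compute which of them are reachable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w=O(n^2/\log\log n)$ be the bound from Theorem~\ref{thm:template}.
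By renaming colors we may assume that the groups are intervals of $\{1,\ldots,\Delta\}$.
Each group contributes at least $n$ to the weight, so a template of weight at most $w$ has at most $w/n$ groups.
Hence there are at most $2^\Delta3^w$ candidates to list.
We run Lemma~\ref{lem:dp} on each one of weight at most $w$, in total time $2^{O(w)}$.

If some run succeeds, it returns a $\Delta$-edge-coloring, which is optimal.
Otherwise $\chi'(G)=\Delta+1$ by Theorem~\ref{thm:template}, and we return the coloring given by Vizing's algorithm.
\end{proof}

\section{Conclusion and further research}\label{sec:concl}

The chromatic index of a simple graph can be computed in time $2^{o(n^2)}$, because some optimal coloring has a short description from which it can be recovered by dynamic programming and K\H{o}nig's theorem.
Three questions remain.
\begin{enumerate}
\item Is there an algorithm running in time $2^{O(n^{2-c})}$ for some $c>0$, or even $2^{O(n\log n)}$?
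Our saving is limited by Lemma~\ref{lem:system}. It may use $2/\eps$ scales, each a fixed power of the next, and only $O(\log\log n)$ such scales are available.
\item What is the best bound on the weight in Theorem~\ref{thm:template}? Any improvement carries over to the running time through Lemma~\ref{lem:dp}.
\item For a fixed $c>0$, can the chromatic index of graphs with $\Delta\ge cn$ be computed in polynomial time?
\end{enumerate}

\end{document}
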